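\documentclass[11pt, notitlepage]{article}
\usepackage{amsmath, amsthm, amssymb, enumerate}
\usepackage[all,cmtip]{xy}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}

\DeclareMathOperator{\K}{K}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Mot}{\mathrm{Mot}}
\newcommand{\Lq}{\mathrm{L}^{\mathrm{q}}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Z}{\mathbb{Z}}
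\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{$L$-theory as algebraic $K$-theory and a $K$-theoretic form of the Novikov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the assembly maps of $L$-theory are assembly maps of algebraic $K$-theory. Given a discrete group $\pi$ and a Poincar\'e category with $\pi$-action, we construct a stable category with $\pi$-action whose $K$-theory assembly map is equivalent to the given $L$-theory assembly map. This holds for the families of finite and of virtually cyclic subgroups, and up to a direct summand for the trivial family.

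We use this to reformulate the Novikov conjecture purely in algebraic $K$-theory, and to identify the kernel of the lift of the assembly map defined by Dotto and Ogle. We also show that, for each group, the $K$-theoretic Farrell--Jones conjecture with coefficients in stable categories implies the Farrell--Jones conjectures in $L$-theory and in real $K$-theory, with finite wreath products.
\end{abstract}

\tableofcontents

\section*{Introduction}

In \cite{DO} Dotto and Ogle approach the Novikov conjecture with the trace methods that B\"okstedt, Hsiang and Madsen \cite{BHM} developed for its analogue in algebraic $K$-theory. For a discrete group $\pi$ the conjecture is equivalent to the injectivity of the assembly map
\[
\cA\colon \Q[\beta]\otimes H_\ast(B\pi;\Q)\longrightarrow \Lq_\ast(\Z[\pi])\otimes\Q,
\]
where $\beta$ is the periodicity class of degree $4$. Their main theorem \cite[Theorem 3]{DO} lifts $\cA$ to a map $\overline{\cA}$ into the genuine $L$-theory of the Burnside group-ring. The real trace shows that $\overline{\cA}$ is non-zero on the polynomials with non-zero constant term, and the conjecture becomes the injectivity of a rank map $d$ on the image of $\overline{\cA}$. This trace argument says nothing about the multiples of $\beta$. Real topological cyclic homology is not expected to do better. Harpaz, Nikolaus and Shah have announced that its geometric fixed points are normal $L$-theory, in which the quadratic classes vanish (see \cite{DMP}).

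In this paper we replace the trace by a map $\delta$ to algebraic $K$-theory which loses no information. It is defined integrally, for all groups and all coefficients. The coefficients are the Poincar\'e categories of \cite{CI}, which include those of rings with anti-involution and of the ring spectra with anti-involution of \cite{DO}. We write $\LL=\mathrm{L}^{\langle-\infty\rangle}$. A Poincar\'e category $\cC$ and a stable category $\Lambda$ with $\pi$-actions define functors on the orbit category
\[
\bL_\cC(\pi/H)=\LL(\cC_{hH})\qquad\mbox{and}\qquad \bK_\Lambda(\pi/H)=\K(\Lambda_{hH}).
\]
We call a family $\cF$ of subgroups \emph{$2$-closed} if it contains every subgroup that has a subgroup of index two in $\cF$. The finite subgroups and the virtually cyclic subgroups form $2$-closed families. So does the trivial subgroup, if $\pi$ has no element of order two. The following is proved in \S\ref{seccomp}.

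\begin{thm}\label{main}
Let $\pi$ be a discrete group and $\cC$ a Poincar\'e category with $\pi$-action. There are a stable category $\Lambda$ with $\pi$-action and a natural transformation $\delta\colon\bL_\cC\to\bK_\Lambda$ with the following properties. In the square of assembly maps
\[
\xymatrix@C=50pt@R=18pt{
\bL_\cC(E_\cF\pi)\ar[r]\ar[d]_\delta&\LL(\cC_{h\pi})\ar[d]_\delta^\simeq\\
\bK_\Lambda(E_\cF\pi)\ar[r]&\K(\Lambda_{h\pi})
}
\]
the right vertical map is an equivalence. The left vertical map is an equivalence for every $2$-closed family $\cF$, and a split monomorphism for the trivial family.
\end{thm}

For the integers this gives the following reformulation, proved in \S\ref{secnov}. We write $Z_\pi\langle g\rangle$ for the centralizer of $g$.

\begin{thm}\label{novikov}
For every discrete group $\pi$ there is a stable category $\Lambda$ with $\pi$-action whose $K$-theory assembly map $\alpha\colon\K(\Lambda)_{h\pi}\to\K(\Lambda_{h\pi})$ has the form
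\[
\Lq(\Z)\wedge\Big(\coprod_{\{[g]\ |\ g^2=1\}}BZ_\pi\langle g\rangle\Big)_+\longrightarrow \mathrm{L}^{\langle-\infty\rangle}(\Z[\pi]),
\]
and restricts on the summand $g=1$ to the $L$-theory assembly map. The kernel of the Dotto--Ogle lift is
\[
\ker\overline{\cA}=\beta\cdot\ker\big(\alpha_\ast|_{\Q[\beta]\otimes H_\ast(B\pi;\Q)}\big).
\]
The following are therefore equivalent:
\begin{enumerate}[i)]
\item the Novikov conjecture holds for $\pi$,
\item the lift $\overline{\cA}$ is injective,
\item the $K$-theory assembly map $\alpha$ is rationally injective on the summand $g=1$.
\end{enumerate}
\end{thm}

The coproduct above is the fixed-points space of the real classifying space $B^\sigma\pi$, on which the real assembly map of \cite{DO} is defined. For one implication, neither the action nor the dependence on $\pi$ is needed. In Proposition \ref{universal} we find a single stable category $\cU$ such that the conclusion of \cite{BHM} for $\pi$, with coefficients in $\cU$ instead of $\Z$, implies the Novikov conjecture for $\pi$.

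Theorem \ref{main} turns statements about $K$-theory assembly maps with arbitrary coefficients into statements about $L$-theory. We say that $\pi$ satisfies the \emph{$K$-theoretic Farrell--Jones conjecture} if the assembly map of $\bK_\Lambda$ for the virtually cyclic subgroups is an equivalence for every stable category $\Lambda$ with $\pi$-action, as in \cite{BKW}. The following is in \S\ref{secFJ}.

\begin{thm}\label{FJ}
Suppose that $\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture. Let $\Gamma$ be a subgroup of the wreath product of $\pi$ with a finite group, or a group containing $\pi$ with finite index. Then for every Poincar\'e category with $\Gamma$-action the assembly maps for the virtually cyclic subgroups in $K$-theory, $L$-theory and non-connective real $K$-theory are equivalences.
\end{thm}

Thus the $K$-theoretic conjecture alone implies the Novikov conjecture, and the Borel conjecture in dimensions at least five (see \cite{BL} for these implications). Until now the $L$-theoretic conjecture has needed its own proof for each class of groups, as in \cite{BL}, and the recent paper \cite{CIV} assumes both conjectures in order to deduce the one for Grothendieck--Witt theory. Passage to overgroups of finite index has been a separate problem \cite{Wang}, usually avoided by building wreath products into the conjecture. Together with known results in $K$-theory we obtain the following.

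\begin{cor}\label{cormain}
Let $\cC$ be any Poincar\'e category with $\pi$-action.
\begin{enumerate}[i)]
\item The Farrell--Jones conjectures in $L$-theory and real $K$-theory hold for $\cC$ if $\pi$ is hyperbolic, finite-dimensional $\mathrm{CAT}(0)$, virtually solvable, a mapping class group, or a lattice in a virtually connected Lie group.
\item The assembly map of $\bL_\cC$ for the finite subgroups is split injective if $\pi$ is a finitely generated linear group with a finite-dimensional classifying space for proper actions.
\end{enumerate}
\end{cor}

The $L$-theoretic part of i) was known for quadratic forms over additive categories. Part ii) was known for those coefficients under a vanishing assumption on negative $K$-groups \cite{Kas}.

The statement one would most like to prove is that the conditions of Theorem \ref{novikov} hold for every group. We do not prove this. The categories $\Lambda$ and $\cU$ come from an existence theorem, and \cite{BHM} does not apply to them. To our knowledge, the rational Novikov conjecture was already known for every group for which our $K$-theoretic hypotheses have been verified.

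We prove Theorem \ref{main} by giving $\cD\otimes\cD^{op}$ a Poincar\'e structure $N\cD$, for each stable category $\cD$. The cross terms of $N$ are hyperbolic. Hence $\cD\mapsto\LL((\cC\otimes N\cD)_{h\pi})$ is a localizing invariant of categories \emph{without} duality. We then represent this invariant by $K$-theory, using Efimov's duality for equivariant localizing motives \cite{Ef} and an equivariant extension of a theorem of Ramzi, Sosnilo and Winges \cite{RSW}.

The norm $N$ has several precedents. Bartels and L\"uck build their $L$-theory transfer from multiplicative hyperbolic forms over spaces of unordered pairs \cite{BL}, and subgroups of index two enter their work for the same reason as ours. The additivity of $N$ modulo hyperbolic terms is modelled on the geometric fixed points of the Hill--Hopkins--Ravenel norm \cite{HHR}. Hilman and Ramzi study norms of localizing motives for finite groups \cite{HR}. Finally, Efimov shows in \cite[Proposition 6.3]{Ef} that the $K$-theoretic Farrell--Jones conjecture implies the one for all finitary localizing invariants of stable categories. Since $L$-theory depends on a duality, it is not one of these invariants, and the norm is what brings it within reach.

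The paper is organized as follows. In \S\ref{secnorm} we construct the norm and prove that its $L$-theory is localizing. In \S\ref{secmot} we show that equivariant localizing invariants are represented by $K$-theory. In \S\ref{seccomp} we compare the assembly maps, and \S\ref{secapp} contains the applications.

\subsection*{Notation and conventions}

Category means $\infty$-category. Stable and Poincar\'e categories are small and idempotent complete, and their colimits and tensor products are idempotent completed. We write $\Cat$ for the category of stable categories, $\Sp^\omega$ for its unit, and $\Cat_\pi=\Fun(B\pi,\Cat)$. The functor $\K$ is non-connective $K$-theory. An exact functor $f$ induces an adjunction $f_!\dashv f^\ast$ on ind-completions. For a space $X$, the colimit of the constant $X$-diagram at $\cD$ is $X\otimes\cD$.

A Karoubi sequence is a cofiber sequence in $\Cat$ or $\Cat_\pi$ whose first functor is fully faithful. Tensor products preserve Karoubi sequences. A \emph{localizing invariant} is a functor to a presentable stable category which preserves the zero object and filtered colimits, and sends Karoubi sequences to cofiber sequences. It then preserves all direct sums.

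For a $\pi$-set $S$ we put $\bK_\Lambda(S)=\K((S\otimes\Lambda)_{h\pi})$ and $\bL_\cC(S)=\LL((S\otimes\cC)_{h\pi})$, with the diagonal actions. A functor $\Psi$ from $\pi$-sets to spectra that preserves coproducts extends to a colimit-preserving functor on $\pi$-spaces, that is, on presheaves on the orbit category. Its assembly map for a family $\cF$ is
\[
\Psi(E_\cF\pi)=\colim_{\pi/H,\ H\in\cF}\Psi(\pi/H)\longrightarrow\Psi(\ast).
\]

\section{The norm of a stable category and its $L$-theory}\label{secnorm}

\subsection{Poincar\'e categories}

By \cite[\S1.3]{CI}, a Poincar\'e structure on a stable category $\cE$ consists of three pieces of data. The first is a symmetric bilinear functor $B(z,z')\simeq\map(z,Dz')$, where $D\colon\cE^{op}\to\cE$ is an equivalence. The second is an exact functor $\ell_\cE\colon\cE^{op}\to\Sp$, the linear part, which we regard as an object of $\Ind(\cE)$. The third is a natural map $\ell_\cE(z)\to B(z,z)^{t\Z/2}$. The quadratic structures are those with zero linear part. We use the following facts.

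\begin{enumerate}
\item[(P1)] Poincar\'e categories form a cocomplete closed symmetric monoidal category. The unit $\one$ is $\Sp^\omega$ with linear part $\mathbb S$ and structure map the Tate diagonal. Colimits and tensor products are computed on underlying categories. The linear part of a tensor product is $\ell_\cE\boxtimes\ell_{\cE'}$, and that of a colimit is the colimit of the left Kan extensions of the linear parts \cite[\S\S5--6]{CI}.

\item[(P2)] A Karoubi sequence $\cE'\xrightarrow{i}\cE\xrightarrow{p}\cE''$ of Poincar\'e functors is a Poincar\'e--Karoubi sequence if and only if $\ell_{\cE'}\to i^\ast\ell_\cE$ and $p_!\ell_\cE\to\ell_{\cE''}$ are equivalences. The corresponding conditions on bilinear parts hold because $i$ and $p$ preserve the dualities. Every thick subcategory closed under the duality starts such a sequence \cite[\S1.3]{CII}.

\item[(P3)] The functor $\LL$ sends Poincar\'e--Karoubi sequences to cofiber sequences and vanishes on hyperbolic categories \cite[Main theorem]{CIV}. It preserves filtered colimits.
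\end{enumerate}

For the last assertion, recall that the undecorated functor $\mathrm L$ preserves filtered colimits. By \cite[Introduction]{CIV}, the cofiber of $\mathrm L\to\LL$ is the Tate construction of the cofiber of the map from connective to non-connective $K$-theory. The Tate construction preserves filtered colimits of spectra that are uniformly bounded above.

\begin{lemma}\label{orbits}
Let $\cC$ be a Poincar\'e category with $\pi$-action.
\begin{enumerate}[i)]
\item The functor $(\cC\otimes-)_{h\pi}$ preserves Poincar\'e--Karoubi sequences of Poincar\'e categories with $\pi$-action.
\item Suppose that $\cE$ has zero linear part and is the direct sum of two $\pi$-invariant subcategories exchanged by the duality. Then $\LL((\cC\otimes\cE)_{h\pi})=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Tensoring with $\cC$ preserves the conditions of (P2), by the formula for the linear part in (P1).

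For the orbits, restriction along $q\colon\cE\to\cE_{h\pi}$ identifies $\Ind(\cE_{h\pi})$ with $\Ind(\cE)^{h\pi}$. For an equivariant functor $f$, the adjunction $f_!\dashv f^\ast$ on orbits is the one induced on fixed points. Thus fully faithful functors are preserved, and so are Karoubi sequences. By (P1) the linear part of $\cE_{h\pi}$ is $(q_!\ell_\cE)_{h\pi}$, and
\[
q^\ast(q_!\ell_\cE)_{h\pi}\simeq\Big(\bigoplus_\pi\ell_\cE\Big)_{h\pi}\simeq\ell_\cE,
\]
since $\pi$ permutes the summands freely. As $q^\ast$ is conservative, the conditions of (P2) pass to the orbits. This proves i).

In ii), the category $(\cC\otimes\cE)_{h\pi}$ again has zero linear part, and is a sum $\cE_1\oplus\cE_2$ of subcategories exchanged by the duality. Its quadratic functor is therefore $B(z,z)_{h\Z/2}\simeq\map(z_1,Dz_2)$. This is the hyperbolic category of $\cE_1$, and (P3) applies.
\end{proof}

\subsection{The norm}

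Let $\cD$ be a stable category. We write $x\boxtimes\bar y$ for the image of $(x,y)$ in $\cD\otimes\cD^{op}$. Exact functors $(\cD\otimes\cD^{op})^{op}\to\Sp$ are the same as bimodules, that is, biexact functors $M\colon\cD^{op}\times\cD\to\Sp$. A bimodule defines a symmetric bilinear functor on $\cD\otimes\cD^{op}$ by
\[
B_M(x\boxtimes\bar y,\ x'\boxtimes\bar y')=M(x,y')\wedge M(x',y),
\]
where the symmetry exchanges the smash factors. The functor $B_M(z,z)^{t\Z/2}$ is exact in $z$. The Tate diagonal of \cite[\S III.1]{NS},
\[
M(x,y)\longrightarrow\big(M(x,y)\wedge M(x,y)\big)^{t\Z/2},
\]
therefore extends uniquely to a map $M(z)\to B_M(z,z)^{t\Z/2}$.

\begin{definition}
The \emph{norm} $N\cD$ is the category $\cD\otimes\cD^{op}$ with bilinear part $B_M$, linear part $M$ and this structure map, for the bimodule $M=\map_\cD$.
\end{definition}

Mapping spectra in a tensor product are smash products of mapping spectra. Hence $B_M$ is represented by the equivalence $D(x\boxtimes\bar y)=y\boxtimes\bar x$, and $N\cD$ is a Poincar\'e category. The construction on bimodules is given by postcomposition with operations on spectra, so it commutes coherently with restriction along exact functors. Since $\cD\mapsto(\cD,\map_\cD)$ is a functor to categories with a bimodule, $N$ is a functor. Each $Nf=f\otimes f^{op}$ preserves the duality. We have $N\Sp^\omega=\one$. Moreover $N$ preserves filtered colimits, by (P1) and because mapping spectra in a filtered colimit are colimits of mapping spectra.

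\begin{example}\label{sets}
For a space $X$, the points of $X$ induce a natural Poincar\'e functor
\[
\Delta\colon X\otimes\one=\colim_XN\Sp^\omega\longrightarrow N(X\otimes\Sp^\omega),
\]
which is an equivalence when $X$ is a point. Let $T$ be a set. The category underlying $N(T\otimes\Sp^\omega)$ is $(T\times T)\otimes\Sp^\omega$. Its duality covers the flip of $T\times T$, and its linear part is supported on the diagonal. Thus
\[
N(T\otimes\Sp^\omega)\simeq(T\otimes\one)\oplus\mathcal O_T,\qquad \mathcal O_T=\bigoplus_{\{s,t\}}\mathcal O_{\{s,t\}},
\]
where the sum runs over the subsets of $T$ with two elements, and $\mathcal O_{\{s,t\}}$ is spanned by the summands $(s,t)$ and $(t,s)$. This decomposition is natural for bijections of $T$, and $\Delta$ is the inclusion of the first summand.
\end{example}

\subsection{The $L$-theory of the norm is localizing}

Let $\cD_s'\to\cD_s\to\cD_s''$ be Karoubi sequences indexed by a finite set $I$. For $S\subset I$ we put
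\[
\cJ(S)=\bigotimes_{s\in S}\cD_s'\otimes\bigotimes_{s\notin S}\cD_s.
\]
We let $\cJ_k$ be the thick subcategory of $\cJ_0=\bigotimes_s\cD_s$ generated by the $\cJ(S)$ with $|S|=k$.

\begin{lemma}\label{cube}
The quotient $\cJ_0/\cJ_1$ is $\bigotimes_s\cD_s''$. The quotient $\cJ_k/\cJ_{k+1}$ is the direct sum of the thick subcategories generated by the images of the $\cJ(S)$ with $|S|=k$.
\end{lemma}

\begin{proof}
Let $e_s$ be the colimit-preserving colocalization of $\Ind(\cD_s)$ onto $\Ind(\cD_s')$, acting on $\Ind(\cJ_0)$ through the $s$-th factor. These functors commute. Their composite $e_S$ over $s\in S$ is the colocalization onto $\Ind(\cJ(S))$. The localization $\lambda$ away from $\cJ_{k+1}$ is the composite of the functors $\cof(e_S\to\id)$ with $|S|=k+1$, so it commutes with every $e_s$. For $k=0$ its image is $\bigotimes_s\Ind(\cD_s'')$, which proves the first claim.

Let $S\neq S'$ have cardinality $k$, and take $u\in\cJ(S)$ and $v\in\cJ(S')$. Their mapping spectrum in the quotient is
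\[
\map(u,\lambda v)\simeq\map(u,e_S\lambda v)\simeq\map(u,\lambda e_{S\cup S'}v)=0.
\]
Thus the stated subcategories are pairwise orthogonal, and they generate the quotient.
\end{proof}

\begin{proposition}\label{localizing}
For every Poincar\'e category $\cC$ with $\pi$-action, the functor
\[
F_\cC\colon\Cat_\pi\longrightarrow\Sp,\qquad F_\cC(\cD)=\LL\big((\cC\otimes N\cD)_{h\pi}\big)
\]
is a localizing invariant.
\end{proposition}

\begin{proof}
The functor is a composite of functors that preserve the zero object and filtered colimits. Let $\cD'\xrightarrow{i}\cD\xrightarrow{p}\cD''$ be a Karoubi sequence in $\Cat_\pi$. Applying Lemma \ref{cube} to this sequence and its opposite gives a filtration
\[
N\cD'=\cJ_2\subset\cJ_1\subset\cJ_0=N\cD,
\]
which is invariant under $\pi$ and under the duality. We give $\cJ_1$ the restricted Poincar\'e structure.

We identify a colimit-preserving endofunctor $\Theta$ of $\Ind(\cD)$ with the bimodule $\map(x,\Theta y)$. The linear part of $N\cD$ is then the identity, and an exact functor $f$ acts by
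\[
(Nf)^\ast\Theta=f^\ast\Theta f_!\qquad\mbox{and}\qquad(Nf)_!\Theta=f_!\Theta f^\ast.
\]
Since $p_!p^\ast\simeq\id$, the sequence $\cJ_1\to N\cD\to N\cD''$ is Poincar\'e--Karoubi by (P2). Since $\id\simeq i^\ast i_!$, so is the sequence $N\cD'\to\cJ_1\to\cJ_1/\cJ_2$.

The cofiber sequence $i_!i^\ast\to\id\to p^\ast p_!$ now reads
\[
(Ni)_!\ell_{N\cD'}\longrightarrow\ell_{N\cD}\longrightarrow(Np)^\ast\ell_{N\cD''}.
\]
Its last term vanishes on $\cJ_1$. Hence the linear part of $\cJ_1$ lies in $\Ind(\cJ_2)$, and the linear part of $\cJ_1/\cJ_2$ is zero. By Lemma \ref{cube} this quotient is the direct sum of the subcategories generated by $\cD'\otimes\cD^{op}$ and by $\cD\otimes(\cD')^{op}$. These are $\pi$-invariant, and the duality exchanges them.

Lemma \ref{orbits} and (P3) now give an equivalence $F_\cC(\cD')\simeq\LL((\cC\otimes\cJ_1)_{h\pi})$, and they identify the latter spectrum with the fiber of $F_\cC(\cD)\to F_\cC(\cD'')$.
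\end{proof}

\section{Equivariant localizing invariants}\label{secmot}

\subsection{Localizing motives}

Let $U\colon\Cat_\pi\to\Mot_\pi$ be the universal localizing invariant. Thus localizing invariants of $\Cat_\pi$ are the same as colimit-preserving functors out of $\Mot_\pi$. We omit the subscript for the trivial group, and we call a functor inverted by $U$ a motivic equivalence. We need two theorems.

\begin{theorem}[Efimov {\cite[Theorem 6.1]{Ef}}]\label{efimov}
The category $\Mot_\pi$ is self-dual, with evaluation given by $(U\Lambda,U\cD)\mapsto\K((\Lambda\otimes\cD)_{h\pi})$. That is, this pairing induces an equivalence from $\Mot_\pi$ to the category of colimit-preserving functors $\Mot_\pi\to\Sp$.
\end{theorem}

\begin{theorem}[Ramzi--Sosnilo--Winges {\cite[Theorem 1.5 and \S2]{RSW}}]\label{rsw}
For the trivial group, $U\colon\Cat\to\Mot$ is the Dwyer--Kan localization at the motivic equivalences, and in particular it is essentially surjective. Every exact functor factors as a fully faithful functor followed by a motivic equivalence. Pushouts of fully faithful functors are fully faithful.
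\end{theorem}

\subsection{Every equivariant motive comes from a category}

We deduce the equivariant form of essential surjectivity, using the strategy of \cite{RSW}. We use repeatedly that $U(\cB\otimes\cD)$ is a localizing invariant both of $\cB\in\Cat$ and of $\cD\in\Cat_\pi$.

\begin{lemma}\label{dense}
Every object of $\Mot_\pi$ is of the form $\colim_{i\in I}U(\cD_i)$ for a small diagram $I\to\Cat_\pi$.
\end{lemma}

\begin{proof}
The category $\Cat$ is compactly generated \cite{BGT}, and hence so is $\Cat_\pi$. Let $\mathcal K$ be the subcategory of compact objects of $\Cat_\pi$, so that $\Cat_\pi=\Ind(\mathcal K)$ lies in the category $\mathcal P(\mathcal K)$ of presheaves of spaces. Let $\widehat U\colon\mathcal P(\mathcal K)\to\Mot_\pi$ be the colimit-preserving extension of $U$. Every presheaf is a colimit of representables, so it suffices to show that $\widehat U$ is essentially surjective.

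Let $\cM$ be the localization of $\mathcal P(\mathcal K)$ at the maps inverted by $\widehat U$. It is presentable by \cite[5.5.4.15 and 5.5.4.16]{HTT}. The induced functor $\Pi\colon\cM\to\Mot_\pi$ is conservative and preserves colimits, so it reflects colimits. Therefore the functor $V\colon\Cat_\pi\to\cM$ preserves filtered colimits and sends Karoubi sequences to cofiber sequences. The object $V(0)$ is initial for the same reason. It is also terminal, since $0$ represents the terminal presheaf. Thus $\cM$ is pointed.

For $\cB\in\Cat$, extend $V(\cB\otimes-)$ by colimits to a functor $\mathcal P(\mathcal K)\to\cM$. Its composite with $\Pi$ factors through $\widehat U$, because $U(\cB\otimes-)$ is localizing. It therefore descends to a colimit-preserving endofunctor $T_\cB$ of $\cM$, with $T_{\Sp^\omega}=\id$ and $T_0=0$. The functor $\cB\mapsto T_\cB$ sends Karoubi sequences to cofiber sequences and inverts motivic equivalences, as one checks on $\mathcal K$ after applying $\Pi$. By Theorem \ref{rsw}, $T_\cB$ depends only on the motive of $\cB$.

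Choose $\cB$ with motive $\Sigma^{-1}U(\Sp^\omega)$. In the Karoubi sequence
\[
\cB\longrightarrow\Ind(\cB)^{\omega_1}\longrightarrow\Ind(\cB)^{\omega_1}/\cB
\]
the middle term has motive zero by the Eilenberg swindle, so the last term has the motive of $\Sp^\omega$. It follows that $T_\cB\Sigma\simeq\Sigma T_\cB\simeq\id$. Hence $\cM$ is stable and $V$ is a localizing invariant. The universal property of $\Mot_\pi$ now provides a section of $\Pi$, so $\Pi$ and $\widehat U$ are essentially surjective.
\end{proof}

\begin{proposition}\label{surjective}
The functor $U\colon\Cat_\pi\to\Mot_\pi$ is essentially surjective.
\end{proposition}

\begin{proof}
First, $U$ preserves pushouts along fully faithful functors. Indeed, the two parallel functors in such a square are fully faithful and have the same quotient.

Second, every $f\colon\cD\to\cE$ in $\Cat_\pi$ factors as a fully faithful functor followed by a motivic equivalence. To see this, use Theorem \ref{rsw} to factor the fold map as $\Sp^\omega\oplus\Sp^\omega\to\mathcal I\to\Sp^\omega$. Let $M_f$ be the pushout of
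\[
\cD\oplus\cE\xleftarrow{\ \id\oplus f\ }\cD\oplus\cD\longrightarrow\mathcal I\otimes\cD.
\]
The right-hand functor is fully faithful, and hence so is $\cD\to M_f$. Since $U(\mathcal I\otimes\cD)\simeq U(\cD)$, the first observation shows that $M_f\to\cE$ is a motivic equivalence.

Now write a given motive as $\colim_{p\in P}U(\cD_p)$, by Lemma \ref{dense}. We may assume that $P$ is a poset \cite[4.2.3.14 and 4.2.3.15]{HTT}. The last vertex map from the poset of non-empty finite chains of $P$ is cofinal, so we may also assume that each $P_{<p}$ is finite. We construct a diagram $\cD'$ and a pointwise motivic equivalence $\cD'\to\cD$ by induction on the height of $p$. To extend $\cD'$ over $p$, we factor
\[
\colim_{q<p}\cD_q'\longrightarrow\cD_p'\longrightarrow\cD_p
\]
as a fully faithful functor followed by a motivic equivalence.

Let $R\subset P$ be finite and downward closed, with a maximal element $p$. Then $\colim_R\cD'$ is the pushout of $\colim_{R\setminus p}\cD'$ and $\cD_p'$ under $\colim_{q<p}\cD_q'$. By induction on $|R|$ and the first observation, $U$ preserves the colimit of $\cD'$ over $R$. Since $P$ is the filtered union of such subsets, we conclude that
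\[
U\big(\colim_P\cD'\big)\simeq\colim_PU(\cD_p')\simeq\colim_PU(\cD_p).\qedhere
\]
\end{proof}

Theorem \ref{efimov} and Proposition \ref{surjective} give the following. For the trivial group it is stated in the introduction of \cite{Ef}.

\begin{theorem}\label{represent}
For every localizing invariant $F\colon\Cat_\pi\to\Sp$ there are $\Lambda\in\Cat_\pi$ and an equivalence $F(\cD)\simeq\K((\Lambda\otimes\cD)_{h\pi})$, natural in $\cD$.\qed
\end{theorem}

\section{The comparison of the assembly maps}\label{seccomp}

\begin{lemma}\label{restricted}
Let $H\in\cF$. Suppose that $\Psi$ is the composite of the restriction from $\pi$-sets to $H$-sets and a coproduct-preserving functor from $H$-sets to spectra. Then $\Psi(E_\cF\pi)\to\Psi(\ast)$ is an equivalence.
\end{lemma}

\begin{proof}
Restriction from $\pi$-spaces to $H$-spaces preserves colimits, so the extension of $\Psi$ to $\pi$-spaces factors through it. As an $H$-space, $E_\cF\pi$ is contractible.
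\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{localizing} and Theorem \ref{represent} there is $\Lambda\in\Cat_\pi$ with a natural equivalence
\[
\LL\big((\cC\otimes N\cD)_{h\pi}\big)\simeq\K\big((\Lambda\otimes\cD)_{h\pi}\big).
\]
Taking $\cD=T\otimes\Sp^\omega$ for a $\pi$-set $T$, the functor $\Delta$ of Example \ref{sets} defines
\begin{equation}\label{delta}
\delta\colon\bL_\cC(T)\longrightarrow\LL\big((\cC\otimes N(T\otimes\Sp^\omega))_{h\pi}\big)\simeq\bK_\Lambda(T).
\end{equation}
This is an equivalence for $T=\ast$, which is the claim about the right vertical map.

For $T=\pi/1$ the decomposition of Example \ref{sets} splits $\delta$, compatibly with the automorphisms of $\pi/1$. Passing to homotopy orbits proves the claim for the trivial family.

Now let $\cF$ be $2$-closed, and put $E=E_\cF\pi$. For $\pi$-sets $S$ and $T$ let $\Psi(S,T)$ be the cofiber of
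\[
\LL\big((S\otimes\cC\otimes(T\otimes\one))_{h\pi}\big)\xrightarrow{\ \Delta\ }\LL\big((S\otimes\cC\otimes N(T\otimes\Sp^\omega))_{h\pi}\big).
\]
This functor preserves coproducts in each variable; for $T$ this uses Proposition \ref{localizing}. We extend it to pairs of $\pi$-spaces. It satisfies $\Psi(-,\ast)=0$, and we must show that $\Psi(\ast,E)=0$.

Let $H\in\cF$. The spectrum $\Psi(\pi/H,T)$ is the cofiber of $\Delta$ on the homotopy orbits for $H$. It therefore depends only on the $H$-set underlying $T$, and it preserves coproducts of $H$-sets by Proposition \ref{localizing} for the group $H$. Lemma \ref{restricted} gives $\Psi(\pi/H,E)\simeq\Psi(\pi/H,\ast)=0$. Taking the colimit over the orbits $\pi/H$, we find that
\[
\Psi(E,E)=0.
\]

Next fix $T=\pi/H$ with $H\in\cF$. Choose representatives $\{s_j,t_j\}$ for the $\pi$-orbits of two-element subsets of $T$, and let $H_j$ be their stabilizers. The category $\mathcal O_T$ of Example \ref{sets} is the direct sum of the categories induced from the $\mathcal O_{\{s_j,t_j\}}$ with their $H_j$-actions. Hence, naturally in $S$,
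\[
\Psi(S,T)\simeq\bigoplus_j\LL\big((S\otimes\cC\otimes\mathcal O_{\{s_j,t_j\}})_{hH_j}\big).
\]
The subgroup of $H_j$ that fixes $s_j$ has index at most two and lies in a conjugate of $H$. Since $\cF$ is $2$-closed, $H_j$ belongs to $\cF$. Applying Lemma \ref{restricted} to each summand shows that $\Psi(E,T)\to\Psi(\ast,T)$ is an equivalence. Taking the colimit over the orbits $T$ gives $\Psi(\ast,E)\simeq\Psi(E,E)=0$.
\end{proof}

\section{Application to the Novikov conjecture}\label{secapp}

\subsection{The reformulation}\label{secnov}

In this subsection $\cC$ is the category of perfect complexes over $\Z$, with its quadratic Poincar\'e structure and the trivial action. Then $\cC_{h\pi}$ is the category of perfect complexes over $\Z[\pi]$ with its quadratic structure. Thus $\LL(\cC)=\Lq(\Z)$ and $\LL(\cC_{h\pi})=\mathrm L^{\langle-\infty\rangle}(\Z[\pi])$. By the Rothenberg sequences, the latter agrees with $\Lq(\Z[\pi])$ after inverting $2$. By periodicity, the assembly map of $\bL_\cC$ for the trivial family is therefore rationally injective if and only if $\cA$ is injective.

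\begin{proof}[Proof of Theorem \ref{novikov}]
Let $\Lambda$ be the category constructed in the proof of Theorem \ref{main}. We compute the Borel $\pi$-spectrum $\K(\Lambda)=\bK_\Lambda(\pi/1)$ from \eqref{delta}.

The linear part of $\cC$ is zero. So $\cC\otimes N(\pi\otimes\Sp^\omega)$ is the quadratic category $(\pi\times\pi)\otimes\cC$, with the duality of $\cC$ twisted by the flip. The diagonal action on $\pi\times\pi$ is free, and $(g,h)\mapsto g^{-1}h$ identifies its orbit set with $\pi$. The flip becomes inversion, and the automorphisms of $\pi/1$ act by conjugation. A pair $\{g,g^{-1}\}$ with $g^2\neq1$ contributes a hyperbolic summand, and an element with $g^2=1$ contributes a copy of $\cC$. Hence
\[
\K(\Lambda)\simeq\Lq(\Z)\wedge\{g\in\pi\ |\ g^2=1\}_+
\]
with the conjugation action, and $\delta$ is the inclusion of the summand $g=1$. Taking homotopy orbits and applying Theorem \ref{main} gives the description of $\alpha$. In particular $\cA$ is the restriction of $\alpha_\ast$ to $\Q[\beta]\otimes H_\ast(B\pi;\Q)$, and i) is equivalent to iii).

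It remains to show that $\ker\overline{\cA}=\beta\cdot\ker\cA$, which also gives the equivalence with ii). Suppose that $\overline{\cA}(x)=0$. By \cite[Theorem 3]{DO} the constant term of $x$ is zero, so $x=\beta y$. Then $\beta\cA(y)=\cA(x)=d\overline{\cA}(x)=0$, and $\cA(y)=0$ by periodicity.

For the converse we recall the construction from \cite[\S4]{DO}. There $d$ has a section $s_\pi$, which for the trivial group is a multiplicative, non-unital map $s$. It satisfies $\cA_{\mathbb A[\pi]}(s\otimes\id)=s_\pi\cA$, where $\cA_{\mathbb A[\pi]}$ is the assembly map of the Burnside group-ring. The lift is $\overline{\cA}=\cA_{\mathbb A[\pi]}(u\otimes\id)$, where $u$ is the unital ring map with $u(\beta)=s(\beta)$. The maps $u$ and $s$ agree on positive powers of $\beta$. Hence $\overline{\cA}(\beta y)=s_\pi\cA(\beta y)$, which vanishes when $\cA(y)=0$.
\end{proof}

For a stable category $\cU$ with the trivial action we write $\cU[\pi]=B\pi\otimes\cU$.

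\begin{proposition}\label{universal}
There is a stable category $\cU$ with the following property. For every discrete group $\pi$ there is a natural commutative square of assembly maps
\[
\xymatrix@C=50pt@R=18pt{
\Lq(\Z)\wedge B\pi_+\ar[r]\ar[d]_\simeq&\mathrm L^{\langle-\infty\rangle}(\Z[\pi])\ar[d]\\
\K(\cU)\wedge B\pi_+\ar[r]&\K(\cU[\pi])\rlap{\ .}
}
\]
If the lower map is rationally injective, then the Novikov conjecture holds for $\pi$.
\end{proposition}

\begin{proof}
Proposition \ref{localizing} and Theorem \ref{represent} for the trivial group give a category $\cU$ with $\K(\cU\otimes\cD)\simeq\LL(\cC\otimes N\cD)$. The functor $\Delta$ induces a transformation
\[
\LL(X\otimes\cC)\longrightarrow\LL\big(\cC\otimes N(X\otimes\Sp^\omega)\big)\simeq\K(X\otimes\cU)
\]
of functors of the space $X$, which is an equivalence at the point. The square compares their assembly maps at $X=B\pi$.
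\end{proof}

\subsection{The Farrell--Jones conjecture}\label{secFJ}

We say that $\pi$ has property $(\cF)$ if the assembly map of $\bK_\Lambda$ for $\cF$ is an equivalence for all $\Lambda\in\Cat_\pi$. The next lemma is the argument of \cite[Proposition 6.3]{Ef}.

\begin{lemma}\label{generation}
The following are equivalent:
\begin{enumerate}[i)]
\item $\pi$ has property $(\cF)$,
\item for every localizing invariant $F\colon\Cat_\pi\to\Sp$ and every $\cD$, the canonical map $\colim_{\pi/H,\,H\in\cF}F(\pi/H\otimes\cD)\to F(\cD)$ is an equivalence,
\item a localizing invariant $\Cat_\pi\to\Sp$ is zero if it vanishes on all categories induced from subgroups in $\cF$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Theorem \ref{represent} the map in ii) is the assembly map of $\bK_{\Lambda\otimes\cD}$ for some $\Lambda$, so i) implies ii). Clearly ii) implies iii). Finally, the cofiber of the assembly map of $\bK_\Lambda$ is a localizing invariant of $\Lambda$. By Lemma \ref{restricted} it vanishes on the categories induced from subgroups in $\cF$, so iii) implies i).
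\end{proof}

Tensor powers now play the role that the norm played in \S\ref{seccomp}.

\begin{proposition}\label{wreath}
Let $G$ be a finite group acting on a finite set $I$. If $\pi$ satisfies the $K$-theoretic Farrell--Jones conjecture, then so does $W=\pi^I\rtimes G$.
\end{proposition}

\begin{proof}
Let $\mathcal V$ be the family of virtually finitely generated abelian subgroups. We show by induction on $|G|$ that $W$ has property $(\mathcal V)$. Let $F$ be a localizing invariant of $\Cat_W$ that vanishes on the categories induced from $\mathcal V$. For a proper subgroup $G'$ of $G$, we apply the inductive hypothesis and Lemma \ref{generation} to the composite of $F$ with induction from $\pi^I\rtimes G'$. This shows that $F$ vanishes on all categories induced from $\pi^I\rtimes G'$.

Let $I_1,\dots,I_r$ be the $G$-orbits of $I$, and fix $\cE\in\Cat_W$. For $\cD_1,\dots,\cD_r$ in $\Cat_\pi$ define
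\[
\Psi(\cD_1,\dots,\cD_r)=F\big(\cE\otimes\cD_1^{\otimes I_1}\otimes\dots\otimes\cD_r^{\otimes I_r}\big).
\]
This functor preserves the zero object and filtered colimits in each variable. A Karoubi sequence $\cD'\to\cD\to\cD''$ in the $j$-th variable gives the $W$-invariant filtration of $\cD^{\otimes I_j}$ from Lemma \ref{cube}. Its smallest term is $(\cD')^{\otimes I_j}$, and its top quotient is $(\cD'')^{\otimes I_j}$. Each intermediate quotient is a direct sum indexed by non-empty proper subsets of $I_j$. Since $G$ acts transitively on $I_j$, the stabilizers of these subsets are proper subgroups $G'$. The intermediate quotients are therefore sums of categories induced from the groups $\pi^I\rtimes G'$, and they remain so after tensoring with the other factors. Hence $\Psi$ is localizing in each variable.

Take $\cD_j=\pi/H_j\otimes\Sp^\omega$ with $H_j$ virtually cyclic. Then $\Psi$ takes the value $F(S\otimes\cE)$ for the $W$-set $S=\prod_j(\pi/H_j)^{I_j}$. Each stabilizer of $S$ contains a finite product of virtually cyclic groups with finite index, so it lies in $\mathcal V$. Thus $F(S\otimes\cE)=0$. Applying Lemma \ref{generation} ii) in each variable in turn gives
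\[
F(\cE)=\Psi(\Sp^\omega,\dots,\Sp^\omega)=0.
\]
This completes the induction.

The groups in $\mathcal V$ satisfy the $K$-theoretic Farrell--Jones conjecture \cite{BKW}. By Lemma \ref{generation}, a localizing invariant of $\Cat_W$ that vanishes on the categories induced from virtually cyclic subgroups therefore vanishes on those induced from $\mathcal V$. So it is zero, and $W$ satisfies the conjecture.
\end{proof}

\begin{proof}[Proof of Theorem \ref{FJ}]
The $K$-theoretic conjecture passes to subgroups, because the assembly map for a category with an action of a subgroup is the assembly map for the induced category. A group containing $\pi$ with finite index embeds in a finite wreath product of the normal core of $\pi$. By Proposition \ref{wreath}, $\Gamma$ therefore satisfies the $K$-theoretic conjecture in both cases.

The virtually cyclic subgroups form a $2$-closed family, so Theorem \ref{main} gives the statement in $L$-theory. Non-connective real $K$-theory is a genuine $\Z/2$-spectrum with underlying spectrum $\K$ and geometric fixed points $\LL$ \cite{CIV}. The underlying spectrum and the geometric fixed points preserve colimits and jointly detect equivalences. Hence the real assembly map is an equivalence as well.
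\end{proof}

\begin{proof}[Proof of Corollary \ref{cormain}]
The groups in i) satisfy the $K$-theoretic Farrell--Jones conjecture by \cite{BKW}, so Theorem \ref{FJ} applies. For the groups in ii), the assembly map of $\bK_\Lambda$ for the finite subgroups is split injective for every $\Lambda\in\Cat_\pi$, by \cite{BCKW}. This family is $2$-closed, so by Theorem \ref{main} the assembly map of $\bL_\cC$ is one of these maps.
\end{proof}

\end{document}
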